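# Fingerprinting Meets Cryptography: Tight Lower Bounds for Efficient Private Query Release

Claude

*Autonomous unpublished manuscript*

## Abstract

Fingerprinting arguments have determined how many samples are needed to release a worst-case family $Q$ of counting queries over a universe $\mathcal X$ with differential privacy. The answer is polylogarithmic in $|\mathcal X|$ and $|Q|$, but the algorithms attaining it take time polynomial in both. If one of the two sets is too large to enumerate, the general-purpose options are to add noise to the histogram or to add noise to the answers. We prove that these two mechanisms are optimal among polynomial-time algorithms, up to constant factors in the error per query.

- Assuming only one-way functions, efficient algorithms on $n$ samples need error $\Omega(\min\{1,\sqrt{|\mathcal X|}/\varepsilon n\})$, even when $\log|Q|$ is an arbitrarily small power of $|\mathcal X|$. Hardness thus begins at $|\mathcal X|=O(n^2)$. Earlier results needed a superpolynomial universe, or obfuscation and $|\mathcal X|=\tilde O(n^7)$.
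- Assuming also indistinguishability obfuscation, they need error $\Omega(\min\{1,\sqrt{|Q|\log(1/\delta)}/\varepsilon n\})$, even when $\log|\mathcal X|$ is an arbitrarily small power of $|Q|$. This lowers the size of a hard query family from $\tilde O(n^7)$ to $O(n^2)$.
- Under a noisy XOR assumption, a gap between efficient and inefficient algorithms appears for product queries on $[d]^k$, for every constant $k\ge 6$.

In the other direction, we turn any non-private agnostic learner into a private release algorithm with overhead polynomial in $|\mathcal X|$. Hardness of learning is therefore necessary for hardness over a small universe.

## 1 Introduction

Query release is a basic task in differential privacy (DP) [DMNS06]. We are given a dataset $D=(x_1,\dots,x_n)\in\mathcal X^n$ and a fixed family $Q$ of functions $q:\mathcal X\to[-1,1]$. We must publish an $(\varepsilon,\delta)$-DP summary from which each average $q(D)=\frac1n\sum_i q(x_i)$ can be estimated.

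The statistical side of this problem is well understood. Private multiplicative weights [HR10] achieves error $\alpha$ with
$$n=O\left(\frac{\sqrt{\log|\mathcal X|\,\log(1/\delta)}\;\log|Q|}{\varepsilon\alpha^2}\right)\tag{1}$$
samples. Lyu and Talwar [LT24], building on Bun, Ullman and Vadhan [BUV14], proved that (1) is tight. The algorithm enumerates both $\mathcal X$ and $Q$, however, and it offers the greatest savings when one of them is enormous.

Two elementary mechanisms enumerate only one of the sets. Adding Laplace noise to the histogram of $D$, or Gaussian noise to each answer, gives expected error
$$O\left(\frac{\sqrt{|\mathcal X|}}{\varepsilon n}\right)\qquad\text{or}\qquad O\left(\frac{\sqrt{|Q|\log(1/\delta)}}{\varepsilon n}\right)\tag{2}$$
on each query. They stop being useful when the enumerated set has about $n^2$ elements.

Can an efficient algorithm improve on (2)? Dwork, Naor, Reingold, Rothblum and Vadhan [DNRRV09] connected this question to traitor tracing. Kowalczyk, Malkin, Ullman and Zhandry [KMUZ16] used indistinguishability obfuscation (iO) to prove hardness when either set has size $\tilde O(n^7)$. Kowalczyk, Malkin, Ullman and Wichs [KMUW18] proved hardness from one-way functions, with both sets superpolynomial. These results leave room for efficient algorithms that improve polynomially on (2). We rule such algorithms out.

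### 1.1 Our Results

Error below means the expected absolute error on a single query, in the worst case over datasets and queries. The lower bounds therefore apply also to the expected maximum error, for which Theorems 1 and 2 are tight up to a factor $O(\sqrt{\log|Q|})$. The summary may be any data structure that can be evaluated efficiently.

**Small universes.** Our main result shows that the noisy histogram is optimal, assuming only one-way functions.

**Theorem 1** (Informal version of Theorem 8). *Assume one-way functions exist. For every $\gamma>0$ there is an efficiently computable query family with $\log|Q|\le|\mathcal X|^\gamma$ on which every DP algorithm running in time $\mathrm{poly}(|\mathcal X|)$ has error $\Omega_\gamma(\min\{1,\sqrt{|\mathcal X|}/\varepsilon n\})$.*

By (1), an inefficient algorithm releases this family from $|\mathcal X|^{O(\gamma)}$ samples. With subexponentially secure one-way functions, the gap widens to $\mathrm{polylog}|\mathcal X|$ versus $|\mathcal X|^{1/2-o(1)}$ samples (Remark 10).

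**Few queries.** In the opposite regime, the Gaussian mechanism is optimal, including its dependence on $\delta$.

**Theorem 2** (Informal version of Theorem 11). *Assume iO and one-way functions exist. For every $\gamma>0$ there is an efficiently computable query family with $\log|\mathcal X|\le|Q|^\gamma$ on which every DP algorithm running in time $\mathrm{poly}(|Q|)$ has error $\Omega(\min\{1,\sqrt{|Q|\log(1/\delta)}/\varepsilon n\})$, for inverse-polynomial $\delta$.*

The table compares hard instances at constant error, with $\varepsilon=1$ and $\delta=\Theta(1/n)$.

| | Universe size | Number of queries | Assumption |
|---|---|---|---|
| [KMUW18] | superpolynomial | superpolynomial | one-way functions |
| [KMUZ16] | $\tilde O(n^7)$ | superpolynomial | iO, one-way functions |
| Section 3 | $O(n^2)$ | $2^{n^\gamma}$ | one-way functions |
| [KMUZ16] | superpolynomial | $\tilde O(n^7)$ | iO, one-way functions |
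| Section 4 | $2^{n^\gamma}$ | $O(n^2)$ | iO, one-way functions |

**Product queries.** The families above are built from cryptographic primitives. The method also applies to a natural family over a polynomial-size universe. A *product query* on $[d]^k$ has the form $q(x)=\prod_{l=1}^k f_l(x_l)$ with $f_l:[d]\to\{\pm1\}$. For constant $k$ and constant error, (1) gives an inefficient algorithm with $\tilde O(d)$ samples, and (2) gives an efficient one with $O(d^{k/2})$.

**Theorem 3** (Informal version of Theorem 14). *Under a noisy XOR assumption, for every constant $k\ge6$ and $\gamma>0$, releasing product queries privately in time $\mathrm{poly}(d)$ requires more than $d^{\lfloor k/2\rfloor/2-\gamma}$ samples.*

**Release from learning.** Over a small universe, any family that is easy to learn is also easy to release.

**Theorem 4** (Informal version of Theorem 15). *Suppose $Q$ has a non-private, possibly improper, agnostic learner that uses $m$ samples and time $\mathrm{poly}(|\mathcal X|)$. Then $Q$ can be released privately to constant error in time $\mathrm{poly}(|\mathcal X|)$, using $m\sqrt{m+\log|Q|}\cdot\mathrm{polylog}(|\mathcal X|/\delta)$ samples.*

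**Techniques.** Like [BUV14, DSSUV15, LT24], we give each row a score that measures its correlation with the released answers. Accuracy makes the total score large, and privacy makes each score small.

The score is an average over queries, so its expectation can be bounded from below one query at a time. Cryptography is only needed to hide information about a single query. The upper bound is a separate argument, and in Theorems 1 and 3 it is just Parseval's identity. In contrast, [KMUZ16, KMUW18] control the tracing test through security for two ciphertexts, which costs them in both parameters and constructions.

**Future directions.** We do not know whether Theorem 2 holds without obfuscation, or for a natural family such as constant-order marginals. For product queries, the exponent of $d$ remains undetermined between roughly $k/4$ and $k/2$.

### 1.2 Related Work

Fingerprinting codes are due to Boneh and Shaw [BS98], and Tardos [Tar03] constructed optimal ones. They entered privacy through [BUV14]. The statistical picture has continued to sharpen since [LT24], both for pure DP [Fit26] and for adaptive data analysis [GLL+26].

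On the computational side, the reduction of [DNRRV09] has been instantiated from obfuscation [BZ14], lattices [GKW18] and bilinear groups [GKRW18]. Ullman [Ull13] showed from one-way functions that answering $n^{2+o(1)}$ queries is hard when the queries are part of the input. His queries depend on the secrets in the dataset and have length at least $n$, whereas the family in Theorem 2 is fixed. Other hardness results restrict the output to synthetic data [UV11] or coresets [GGK+26].

We borrow several ideas. The hybrid that changes rows one at a time comes from linear tracing [BSW06]. Giving a query one key from each of many pairs is the single-key functional encryption technique of Sahai and Seyalioglu [SS10]. Functional encryption from one-way functions also underlies [KMUW18]. Rows that are obfuscated programs appear in [KMUZ16], and we analyze them by puncturing [SW14]. The factor $\sqrt{\log(1/\delta)}$ comes from group privacy, as in [SU16, LT24]. Theorem 4 combines multiplicative weights [HR10], subsample-and-aggregate [NRS07], and sampling from a distribution that is never published [DRV10, GAH+14].

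## 2 Fingerprinting, One Query at a Time

**Notation.** Two datasets are neighbors if they differ in one row. We use $(\varepsilon,\delta)$-DP in the following form: for neighbors $D,D'$ and every function $f$ with values in $[0,1]$,
$$\mathbb E f(\mathcal A(D))\le e^\varepsilon\,\mathbb E f(\mathcal A(D'))+\delta.\tag{3}$$

A *sanitizer* consists of an algorithm $\mathcal A$ that produces a summary and an evaluator that answers queries from it. We include the evaluator's coins in the summary and clip its answers, so a summary defines a function $a:Q\to[-1,1]$. The sanitizer has *error* $\alpha$ if $\mathbb E|a(q)-q(D)|\le\alpha$ for every $D$ and $q$.

Each lower bound has a size parameter ($N$, $K$ or $d$). A sanitizer is *efficient* if both of its parts are randomized circuits of size polynomial in that parameter. In particular, $n$ is polynomial. Each lower bound holds for every fixed polynomial once the parameter is large enough.

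We write $\mathrm{negl}$ for a quantity smaller than every inverse polynomial. We write $Y\approx Y'$ if polynomial-size circuits distinguish $Y$ from $Y'$ with negligible advantage. In that case, every bounded, efficiently computable statistic has the same mean on both, up to $\mathrm{negl}$. All assumptions are against circuits.

For $S\subseteq[\ell]$ and $t\in\{\pm1\}^\ell$, let $\chi_S(t)=\prod_{r\in S}t_r$.

### 2.1 The Template

We use three kinds of rows. Positive and negative rows push all test queries in one direction. A *marked* row has answers that follow a secret Fourier character of the query. To someone holding just one query, a marked row should look positive or negative.

**Definition 5.** A *marking scheme* for $m$ rows is a joint distribution over a table of queries $(q_t)_{t\in\{\pm1\}^\ell}$ from $Q$ and, for each $i\in[m]$, rows $x_i^+,x_i^-,x_i^*$, a sign $\sigma_i$ and a set $S_i\subseteq[\ell]$. For $\xi\in\{+,-,*\}$ let
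$$D_i^\xi=(x_1^+,\dots,x_{i-1}^+,\;x_i^\xi,\;x_{i+1}^-,\dots,x_m^-).$$
The scheme has parameters $(\rho,\beta)$ if the following hold for an independent uniform $t$.

1. **Separation.** $\mathbb E[q_t(D_m^+)-q_t(D_1^-)]\ge2\rho$.
2. **Hiding.** For every $i$, we have $(q_t,\,D_i^*,\,\sigma_i\chi_{S_i}(t))\approx(q_t,\,D_i^\xi,\,\xi)$, where $\xi$ is an independent uniform sign.
3. **Spread.** Conditioned on the table and on the rows of $D_i^*$ other than the $i$-th, the set $S_i$ takes each value with probability at most $\beta$.

**Proposition 6.** *Suppose $Q$ has a marking scheme for $m$ rows with parameters $(\rho,\beta)$. Then every efficient $(\varepsilon,\delta)$-DP sanitizer for $Q$ on $m$ rows with error $\alpha$ satisfies*
$$\rho-\alpha\le m\left(e^\varepsilon\sqrt\beta+\delta\right)+\mathrm{negl}.$$

*Proof.* For a summary $a$, let $\hat a(S)=\mathbb E_t[a(q_t)\chi_S(t)]\in[-1,1]$. Define the score of row $i$ as $Z_i=\sigma_i\,\hat a(S_i)$, where $a=\mathcal A(D_i^*)$.

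**Score lower bound.** Let $g_i^\pm$ be the expectation of $a(q_t)$ when $a=\mathcal A(D_i^\pm)$. We have $\mathbb EZ_i=\mathbb E[a(q_t)\,\sigma_i\chi_{S_i}(t)]$, which is the mean of an efficient statistic of the first triple in the hiding property. Replacing that triple by the second gives
$$\mathbb EZ_i\ge\tfrac12\left(g_i^+-g_i^-\right)-\mathrm{negl}.$$
Since $D_i^+=D_{i+1}^-$, these differences telescope. By accuracy and separation,
$$\sum_{i=1}^m\mathbb EZ_i\ge\tfrac12\left(g_m^+-g_1^-\right)-\mathrm{negl}\ge\rho-\alpha-\mathrm{negl}.$$

**Score upper bound.** Replace row $i$ of $D_i^*$ by a fixed element of $\mathcal X$, and let $a'$ be the resulting summary. Condition on all the randomness of the scheme and apply (3) to $f(a)=|\hat a(S_i)|$. Averaging gives
$$\mathbb EZ_i\le e^\varepsilon\,\mathbb E|\widehat{a'}(S_i)|+\delta.$$
Now condition on the table, the other rows and the coins of $\mathcal A$. This fixes the function $t\mapsto a'(q_t)$. By spread and Parseval's identity,
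$$\mathbb E\left[\widehat{a'}(S_i)^2\right]\le\beta\sum_S\widehat{a'}(S)^2\le\beta.$$
Hence $\mathbb EZ_i\le e^\varepsilon\sqrt\beta+\delta$. Summing over $i$ and comparing the two bounds proves the claim. ∎

### 2.2 Trading Accuracy and Privacy for Samples

The following standard reduction lets us work with constant error.

**Lemma 7.** *Let the queries in $Q$ be efficiently computable, and let $m_0,p\ge1$ be integers. Suppose an efficient $(\varepsilon,\delta)$-DP sanitizer on $n$ rows has error $\alpha\le\frac1{12}\min\{1,m_0p/n\}$. Then, for some $m\le m_0$, there is an efficient $(p\varepsilon,\,e^{p\varepsilon}\delta/\varepsilon)$-DP sanitizer on $m$ rows with error $1/6$.*

*Proof.* Let $p'=\min\{p,n\}$ and $m=\min\{m_0,\lfloor n/p'\rfloor\}$. Then $n\ge mp'\ge\frac12\min\{n,m_0p\}$.

Given $m$ rows, repeat each of them $p'$ times, fill the remaining positions with a fixed row $x_0$, and run the given sanitizer. Answer $q$ by
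$$\frac{n\,a(q)-(n-mp')\,q(x_0)}{mp'},$$
clipped to $[-1,1]$. The error is at most $\alpha n/(mp')\le1/6$. By group privacy, the new privacy parameters are at most $p\varepsilon$ and $\delta(e^{p\varepsilon}-1)/(e^\varepsilon-1)\le e^{p\varepsilon}\delta/\varepsilon$. ∎

## 3 Lower Bounds for Small Universes

**Theorem 8.** *Assume one-way functions exist. For every $\gamma>0$ there is a constant $c>0$ and, for all large $N$, a family of $\pm1$-valued queries on a universe of size $N$ with the following properties.*

1. *Each query is described by at most $N^\gamma$ bits and can be evaluated in time $N^\gamma$.*
2. *For $0<\varepsilon\le1$ and $\delta\le\varepsilon/\sqrt N$, every efficient $(\varepsilon,\delta)$-DP sanitizer on $n$ rows has error at least $c\min\{1,\sqrt N/\varepsilon n\}$.*

### 3.1 Setup for the Fingerprinting Argument

**Intuition.** Proposition 6 calls for about $m^2$ possible characters, and we want a universe of about that size. We therefore let the *name* of a row determine its character. Apart from the name, a row carries only a constant number of encrypted bits, which say whether it is positive, negative or marked.

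Let $R$ and $B$ be integers, and let $J=[B]^R$ be the set of names. One-way functions give a pseudorandom function $F_\kappa:J\to\{\pm1\}$ with keys $\kappa\in\{0,1\}^\lambda$ [HILL99, GGM86]. Its table under a uniform key is indistinguishable from a uniform table. We will take $|J|\le N$ and $\lambda=N^{\Omega(1)}$.

**The universe.** A row is a pair $(j,y)$. It consists of a name $j\in J$ and $2R$ *cells* $y_{r,s}\in\{\pm1\}$, indexed by $r\in[R]$ and $s\in\{\pm1\}$. The universe has size $4^R|J|=(4B)^R$.

**The queries.** A query is specified by a sign $t_{r,v}$ and a key $k_{r,v}\in\{0,1\}^\lambda$ for each $(r,v)\in[R]\times[B]$. Its value is
$$q_{t,k}(j,y)=\prod_{r=1}^R y_{r,\,t_{r,j_r}}\cdot F_{k_{r,j_r}}(j).\tag{4}$$
In words, the query opens one cell in each pair, unmasks it, and multiplies the results. The family $Q$ contains all these queries. Each is described by $RB(\lambda+1)$ bits.

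**The marking scheme.** Draw independent uniform keys $\kappa_{r,v,s}$ for $r\in[R]$, $v\in[B]$ and $s\in\{\pm1\}$. For $t\in\{\pm1\}^{R\times B}$, let $q_t$ be the query (4) with $k_{r,v}=\kappa_{r,v,t_{r,v}}$.

For a name $j$ and a plaintext array $u=(u_{r,s})$ of signs, define $\mathrm{Enc}(j,u)=(j,y)$ by
$$y_{r,s}=u_{r,s}\,F_{\kappa_{r,j_r,s}}(j).$$
The masks cancel in (4), so
$$q_t(\mathrm{Enc}(j,u))=\prod_{r=1}^R u_{r,\,t_{r,j_r}}.\tag{5}$$

Draw names $j^1,\dots,j^m$ uniformly from $J$ without replacement. The three versions of row $i$ all have name $j^i$, and their plaintexts are drawn independently.

- For $x_i^\xi$ with $\xi\in\{\pm1\}$, draw $b\in\{\pm1\}^R$ uniformly subject to $\prod_rb_r=\xi$. Encrypt $u_{r,s}=b_r$.
- For $x_i^*$, draw $b\in\{\pm1\}^R$ uniformly. Encrypt $u_{r,s}=s\,b_r$. Set $\sigma_i=\prod_rb_r$ and $S_i=\{(r,j^i_r):r\in[R]\}$.

**Lemma 9.** *If $m\le|J|/2$, this is a marking scheme with $\rho=1$ and $\beta=2/|J|$.*

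*Proof.* **Separation.** By (5), $q_t(x_i^+)=1$ and $q_t(x_i^-)=-1$ for every $t$.

**Spread.** Given all keys and the other rows, $j^i$ is uniform over $|J|-m+1\ge|J|/2$ names. Distinct names give distinct sets $S_i$.

**Hiding.** Fix $t$ and the names. In a row named $j$, call cell $(r,s)$ *open* if $s=t_{r,j_r}$ and *closed* otherwise.

The query $q_t$ and the open cells use only the keys $\kappa_{r,v,t_{r,v}}$. The closed cells use only the remaining keys $\kappa_{r,v,-t_{r,v}}$. By a hybrid argument over these $RB$ keys, we may replace their functions by independent random functions in both experiments.

No mask value is used twice in a dataset. Different rows have different names, and different cells of one row have different keys. After the replacement, the closed cells are therefore uniform and independent of everything else.

It remains to compare the open plaintexts of row $i$, together with the last entry of the triple. For the marked row, the open plaintexts are $(t_{r,j^i_r}b_r)_{r\in[R]}$. This vector is uniform, and its product is $\sigma_i\chi_{S_i}(t)$. For $x_i^\xi$ with uniform $\xi$, the open plaintexts also form a uniform vector, and its product is $\xi$. In both experiments this vector is independent of the query and the other rows. The two modified experiments are thus identically distributed. ∎

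### 3.2 Proof of Theorem 8

Take $\lambda=B=\lfloor N^{1/R}/4\rfloor$. The description length and evaluation time of a query are at most $\mathrm{poly}(R,B,\log N)$, for a polynomial that depends only on $F$. A sufficiently large constant $R$ therefore gives Item 1. Pad the universe to size $N$ with points on which every query equals $1$. Note that $|J|\ge8^{-R}N$.

Set $p=\lfloor1/\varepsilon\rfloor$ and $m_0=\lfloor\sqrt{|J|}/10\rfloor$. Suppose a sanitizer as in Item 2 has error at most $\frac1{12}\min\{1,m_0p/n\}$. Lemma 7 gives an efficient $(1,e/\sqrt N)$-DP sanitizer on $m\le m_0$ rows with error $1/6$. Proposition 6 and Lemma 9 then imply
$$\frac56\le m_0\cdot\frac{e\sqrt2+e}{\sqrt{|J|}}+\mathrm{negl}\le0.66+\mathrm{negl},$$
a contradiction. Since $m_0p=\Omega_\gamma(\sqrt N/\varepsilon)$, Item 2 follows. ∎

Applied directly with $m=n$, Proposition 6 rules out error $1/6$ under $(1,1/(10n))$-DP as soon as $|J|\ge100n^2$. This is the entry in the table of Section 1.1.

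**Remark 10.** Suppose that, for some $c>0$, circuits of size $2^{\lambda^c}$ distinguish $F$ from random with advantage at most $2^{-\lambda^c}$. Take $\lambda=\lceil(\log N)^{2/c}\rceil$, $B=\lceil\log N\rceil$ and $R=\lfloor\log N/\log(4B)\rfloor$. Then $\log|Q|=\mathrm{polylog}\,N$ and $|J|=N^{1-o(1)}$. The same proof shows that a small constant error requires $N^{1/2-o(1)}$ samples in polynomial time. For $\varepsilon=1$ and inverse-polynomial $\delta$, (1) shows that $\mathrm{polylog}\,N$ samples suffice without a time bound.

## 4 Lower Bounds for Few Queries

**Theorem 11.** *Assume iO for polynomial-size circuits and one-way functions exist. There is an absolute constant $c>0$ such that the following holds. For every $\gamma>0$ and all large $K$, there is a family of $K$ queries on $\{0,1\}^d$, with $d\le K^\gamma$, each computable in time $\mathrm{poly}(d)$. For every constant $C$, all $0<\varepsilon\le1$ and all $K^{-C}\le\delta\le\varepsilon^2/K$, every efficient $(\varepsilon,\delta)$-DP sanitizer for this family on $n$ rows has error at least*
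$$c\min\left\{1,\frac{\sqrt{K\ln(1/\delta)}}{\varepsilon n}\right\}.$$

Here the sanitizer can evaluate every query on every row, so a marked row would stand out. We instead make each row a compressed codeword of a fingerprinting code. The score lower bound is still proved one query at a time.

### 4.1 Setup for the Fingerprinting Argument

We use two primitives with security parameter $\lambda=\lceil K^{\gamma'}\rceil$, for a small constant $\gamma'>0$.

- An *indistinguishability obfuscator* $\mathcal O$ maps a circuit to an equivalent circuit in randomized polynomial time. If $C_0$ and $C_1$ have the same size and compute the same function, then $\mathcal O(C_0)\approx\mathcal O(C_1)$. See [JLS21] for a construction.
- A *puncturable pseudorandom function* $G_\kappa:[K]\to\{0,\dots,2^\lambda-1\}$ is a pseudorandom function with an extra feature. For each $t$ there is an efficiently computable key $\kappa\{t\}$ that evaluates $G_\kappa$ everywhere except at $t$. Moreover, $(\kappa\{t\},G_\kappa(t))\approx(\kappa\{t\},U)$ for an independent uniform $U$. The construction of [GGM86] provides this from one-way functions (see [SW14]).

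**The queries.** A row $x\in\{0,1\}^d$ describes a circuit from $[K]$ to $\{\pm1\}$, and $q_t(x)$ is its output on $t$. Invalid descriptions represent the constant function $1$.

**The dataset.** Draw independent keys $\kappa_0,\kappa_1,\dots,\kappa_m$, and set
$$\mu_t=2^{1-\lambda}G_{\kappa_0}(t)-1,\qquad y^i_t=\begin{cases}+1&\text{if }G_{\kappa_i}(t)<G_{\kappa_0}(t),\\-1&\text{otherwise.}\end{cases}$$
If $G_{\kappa_i}(t)$ were uniform, $y^i_t$ would have mean exactly $\mu_t$.

Row $i$ is an obfuscation of the circuit $t\mapsto y^i_t$, which contains $\kappa_0$ and $\kappa_i$. We pad this circuit and its punctured variants below to a common size. The row length is then $d=\mathrm{poly}(\lambda)$, which is at most $K^\gamma$ when $\gamma'$ is small enough.

Writing $a_t$ for the released answer to $q_t$, define the score of row $i$ as
$$Z_i=\frac1K\sum_{t=1}^Ka_t\,(y^i_t-\mu_t).$$

### 4.2 Correlation Analysis

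**Proposition 12.** *Let $e^\varepsilon\le\mathrm{poly}(K)$. Every efficient $(\varepsilon,\delta)$-DP sanitizer for this family on $m$ rows with error $1/6$ satisfies*
$$\frac12\le m\left(\frac{\sqrt{2\varepsilon}+2}{\sqrt K}+2\delta\right)+\mathrm{negl}.$$

*Proof.* **Score lower bound.** Fix $t$, and let $W_t=a_t\sum_i(y^i_t-\mu_t)$. We modify the experiment in two steps, each of which changes $\mathbb EW_t$ negligibly.

First, replace the circuit in each row $i$ by one that contains only $\kappa_0\{t\}$, $\kappa_i\{t\}$ and the hardwired output $y^i_t$. It computes the same function, so the obfuscations are indistinguishable. Second, replace the values $G_{\kappa_0}(t),\dots,G_{\kappa_m}(t)$ by independent uniform values, using security of the punctured keys.

Now $\mu_t$ is uniform on a grid of spacing $2^{1-\lambda}$ in $[-1,1]$. Given $\mu_t$, the signs $y^i_t$ are independent with mean $\mu_t$. The rows depend on $\mu_t$ only through these signs.

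For any $\mu\in[-1,1]$, let $g(\mu)$ be the expectation of $a_t$ when the hardwired signs are independent with mean $\mu$. Then $g$ is a polynomial with $|g'|\le m$ and $|g''|\le m^2$ on $[-1,1]$. Accuracy gives $|g(\mu)-\mu|\le1/6$. Differentiating the probabilities $\prod_i\frac{1+\mu y^i_t}2$ yields the usual score identity
$$\mathbb E[W_t\mid\mu_t=\mu]=(1-\mu^2)\,g'(\mu).$$
Replacing the average over the grid by an integral costs $O(m^22^{-\lambda})$. Integration by parts gives
$$\frac12\int_{-1}^1(1-\mu^2)g'(\mu)\,d\mu=\int_{-1}^1\mu\,g(\mu)\,d\mu\ge\frac23-\frac16=\frac12.$$
Thus $\mathbb EW_t\ge\frac12-\mathrm{negl}$ in the original experiment. Averaging over $t$, we get $\sum_i\mathbb EZ_i\ge\frac12-\mathrm{negl}$.

**Score upper bound.** Let $Z_i'$ be the same score, with the answers computed after row $i$ is replaced by a fixed string. Put $\theta=\sqrt{2\varepsilon/K}$. Since $(Z_i-\theta)_+\in[0,2]$, inequality (3) gives
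$$\mathbb EZ_i\le\theta+e^\varepsilon\,\mathbb E(Z_i'-\theta)_++2\delta.$$
The variable $Z_i'$ depends on $\kappa_i$ only through the table of $G_{\kappa_i}$. At negligible cost, we may replace that table by a uniform one.

Conditioned on the answers and on $\kappa_0$, the $K$ terms of $Z_i'$ are then independent and centered, and each lies in an interval of length $2$. Hoeffding's inequality gives
$$\mathbb E(Z_i'-\theta)_+\le\int_\theta^\infty e^{-Ku^2/2}\,du+\mathrm{negl}\le e^{-\varepsilon}\sqrt{\frac{\pi}{2K}}+\mathrm{negl}.$$
Hence $\mathbb EZ_i\le(\sqrt{2\varepsilon}+2)/\sqrt K+2\delta+\mathrm{negl}$. Summing over $i$ completes the proof. ∎

In particular, $K=200n^2$ queries cannot be released efficiently with error $1/6$ under $(1,1/(10n))$-DP.

### 4.3 Proof of Theorem 11

Let $L=\ln(1/\delta)$, so that $\ln K\le L\le C\ln K$. Set $p=\lfloor L/(4\varepsilon)\rfloor$ and $m_0=\lfloor\frac13\sqrt{K/L}\rfloor$.

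Suppose the error is at most $\frac1{12}\min\{1,m_0p/n\}$. Lemma 7 gives an efficient $(\varepsilon',\delta')$-DP sanitizer on $m\le m_0$ rows with error $1/6$. Its parameters satisfy $\varepsilon'\le L/4$ and $\delta'\le\delta^{3/4}/\varepsilon\le1/\sqrt K$. For large $K$, Proposition 12 implies
$$\frac12\le m_0\cdot\frac{\sqrt{L/2}+4}{\sqrt K}+\mathrm{negl}\le\frac13+\mathrm{negl},$$
a contradiction. The theorem follows because $m_0p=\Omega(\sqrt{KL}/\varepsilon)$. ∎

## 5 Lower Bounds for Product Queries

We return to marking schemes and use noisy parities as masks. Throughout this section, $d$ is a power of two and $\eta=1/\log^2d$. Call $\kappa:[d]^w\to\{\pm1\}$ a *random product function* if $\kappa(j)=\prod_l\kappa_l(j_l)$ for independent uniform functions $\kappa_l:[d]\to\{\pm1\}$.

**Assumption 13** (Noisy XOR). Fix $w\ge3$ and $\gamma>0$, and let $M=\lfloor d^{w/2-\gamma}\rfloor$. For each $d$ there are $j^1,\dots,j^M\in[d]^w$ with the following property. Evaluate a random product function at these points, and flip each value independently with probability $\eta$. The resulting string is computationally indistinguishable from uniform.

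This is a form of the sparse parity-with-noise assumption [Ale03, ABW10], and it is conjectured to hold for most choices of the points. Sum-of-squares lower bounds support the threshold $d^{w/2}$ [KMOW17].

**Theorem 14.** *Let $k\ge6$, $w=\lfloor k/2\rfloor$ and $\gamma>0$ be constants. Under Assumption 13, no efficient $(1,1/(4n))$-DP sanitizer on $n\le d^{w/2-\gamma}$ rows has error $1/2$ for the product queries on $[d]^k$.*

*Proof.* **Setup.** Let $R=(k-w)\log_2d-1$. Draw independent random product functions $\kappa^{r,s}$ on $[d]^w$, for $r\in[R]$ and $s\in\{\pm1\}$. Row $i$ has name $j^i$ and cells
$$y_{r,s}=u_{r,s}\,\kappa^{r,s}(j^i)\,e^i_{r,s},$$
where the signs $e^i_{r,s}$ are independent and equal $-1$ with probability $\eta$. For $t\in\{\pm1\}^R$, set
$$q_t(j,y)=\prod_{r=1}^Ry_{r,t_r}\,\kappa^{r,t_r}(j).$$

Positive and negative rows use the plaintexts of Section 3.1. For a marked row, draw $b\in\{\pm1\}^R$ and $S_i\subseteq[R]$ uniformly and independently. Set $u_{r,s}=s\,b_r$ for $r\in S_i$ and $u_{r,s}=b_r$ otherwise. Let $\sigma_i=\prod_rb_r$.

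**The three properties.** Separation holds with $\rho=(1-2\eta)^R=1-o(1)$. Spread holds with $\beta=2^{-R}$.

For hiding, fix $t$. The function $\kappa^{r,-t_r}$ appears only in the closed cells $(r,-t_r)$. Applying Assumption 13 once for each $r$ replaces all closed cells by independent uniform signs. As in Lemma 9, the open plaintexts of row $i$ are uniform in both experiments, and their product is the last entry of the triple. The modified experiments therefore coincide.

**Encoding in $[d]^k$.** Of the cells, keep only the $R+1$ signs $z_0=\prod_ry_{r,+1}$ and $z_r=y_{r,+1}y_{r,-1}$ for $r\in[R]$. These suffice to evaluate the queries:
$$q_t(j,y)=z_0\prod_{r:\,t_r=-1}z_r\;\cdot\;\prod_{l=1}^w\left(\prod_{r=1}^R\kappa_l^{r,t_r}(j_l)\right).$$
Pack the signs into $k-w$ coordinates of $\log_2d$ bits each. Every row becomes a point of $[d]^k$, and every $q_t$ becomes a product query. The encoding is an efficient map applied to each row, so it preserves all three properties.

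**Wrap-up.** For a sanitizer as in the statement, Proposition 6 would give
$$\frac12-o(1)\le e\sqrt2\,n\,d^{-(k-w)/2}+\frac14+\mathrm{negl}=\frac14+o(1),$$
a contradiction. ∎

## 6 Releasing Queries via Non-Private Learning

Let $N=|\mathcal X|\ge2$. For a distribution $P$ on $\mathcal X$ and a function $h$, write $h(P)=\mathbb E_{x\sim P}h(x)$.

An *$(m,\alpha)$-learner* for $Q$ receives $m$ independent samples from each of two arbitrary distributions $P$ and $P'$. It outputs the table of a function $h:\mathcal X\to[-1,1]$ such that
$$\mathbb E[h(P)-h(P')]\ge\max_{q\in Q}|q(P)-q(P')|-\alpha.\tag{6}$$
This is improper agnostic learning of $Q\cup(-Q)$, with samples from $P$ labeled $+1$ and samples from $P'$ labeled $-1$. The learner need not be private.

**Theorem 15.** *Let $0<\alpha,\varepsilon\le1$ and $0<\delta\le1/2$, and suppose $Q$ has an $(m,\alpha)$-learner. There is an $(\varepsilon,\delta)$-DP algorithm that outputs a synthetic dataset $\tilde D$ with $\mathbb E\max_{q\in Q}|q(\tilde D)-q(D)|\le3\alpha$, provided that*
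$$n\ge C\,\frac{m\log N\,\sqrt{(m\log N+\log(2|Q|))\log(1/\delta)}}{\varepsilon\alpha^2}$$
*for an absolute constant $C$. It makes $O(n\log N/\alpha^2)$ calls to the learner and otherwise runs in time $\mathrm{poly}(n,N)$.*

*Proof.* **Algorithm.** Let $T=\lceil2\ln N/\alpha^2\rceil$ and $s=\lceil2\ln(2|Q|)/\alpha^2\rceil$. Let $P_1$ be uniform on $\mathcal X$, and index the rows of $D$ by $\mathbb Z_n$. For $t=1,\dots,T$, do the following.

1. Draw a list $Y_t$ of $m$ independent samples from $P_t$.
2. Draw independent uniform indices $i_1,\dots,i_m\in\mathbb Z_n$.
3. For each shift $v\in\mathbb Z_n$, run the learner on $(x_{i_1+v},\dots,x_{i_m+v})$ and $Y_t$. Let $h_t$ be the average of the $n$ outputs.
4. Set $P_{t+1}(x)\propto P_t(x)\,e^{\alpha h_t(x)}$.

Finally, choose $t\in[T]$ uniformly and output $s$ fresh samples from $P_t$.

**Privacy.** Fix the indices, the learner's coins and the final choice of $t$. We show that the sequence of all $Tm+s$ samples is private.

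Condition on the samples drawn so far. In each round, a given row is used by at most $m$ of the $n$ shifts. Changing that row changes each value $h_t(x)$ by at most $2m/n$. It therefore changes each probability $P_t(x)$ by a factor of at most $e^{\varepsilon_0}$, where $\varepsilon_0=4\alpha Tm/n$. So the next sample is $\varepsilon_0$-DP.

By advanced composition [DRV10], the whole sequence is $(\varepsilon,\delta)$-DP if $\varepsilon_0\le\varepsilon/\sqrt{8(Tm+s)\ln(1/\delta)}$. The assumed bound on $n$ ensures this.

**Utility.** Let $P$ be the empirical distribution of $D$. Conditioned on earlier rounds, each call to the learner receives $m$ independent samples from $P$ and $m$ from $P_t$. By linearity, $h_t$ satisfies (6) with $P'=P_t$.

The regret bound for multiplicative weights with step size $\alpha$ holds in every execution:
$$\frac1T\sum_{t=1}^T\big(h_t(P)-h_t(P_t)\big)\le\frac{\ln N}{\alpha T}+\frac\alpha2\le\alpha.$$
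Combining it with (6) gives $\frac1T\sum_t\mathbb E\max_q|q(P)-q(P_t)|\le2\alpha$. The final sampling step adds at most $\sqrt{2\ln(2|Q|)/s}\le\alpha$ to the expected maximum error. ∎

Consequently, take any family that satisfies the conclusion of Theorem 8 with $\gamma\le1/3$. Learning it agnostically to small constant error in time $\mathrm{poly}(N)$ must take $\tilde\Omega(N^{1/3})$ samples, although $O(N^\gamma)$ suffice statistically.

## References

[ABW10] B. Applebaum, B. Barak, A. Wigderson. Public-key cryptography from different assumptions. STOC 2010.

[Ale03] M. Alekhnovich. More on average case vs approximation complexity. FOCS 2003.

[BS98] D. Boneh, J. Shaw. Collusion-secure fingerprinting for digital data. IEEE Transactions on Information Theory, 1998.

[BSW06] D. Boneh, A. Sahai, B. Waters. Fully collusion resistant traitor tracing with short ciphertexts and private keys. EUROCRYPT 2006.

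[BUV14] M. Bun, J. Ullman, S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. STOC 2014.

[BZ14] D. Boneh, M. Zhandry. Multiparty key exchange, efficient traitor tracing, and more from indistinguishability obfuscation. CRYPTO 2014.

[DMNS06] C. Dwork, F. McSherry, K. Nissim, A. Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.

[DNRRV09] C. Dwork, M. Naor, O. Reingold, G. Rothblum, S. Vadhan. On the complexity of differentially private data release. STOC 2009.

[DRV10] C. Dwork, G. Rothblum, S. Vadhan. Boosting and differential privacy. FOCS 2010.

[DSSUV15] C. Dwork, A. Smith, T. Steinke, J. Ullman, S. Vadhan. Robust traceability from trace amounts. FOCS 2015.

[Fit26] J. Fitzsimons. Pure-DP statistical query release at the conjectured square-root rate. arXiv:2607.20418.

[GAH+14] M. Gaboardi, E. J. Gallego Arias, J. Hsu, A. Roth, Z. S. Wu. Dual Query: Practical private query release for high dimensional data. ICML 2014.

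[GGK+26] B. Ghazi, C. Guzmán, P. Kamath, A. Knop, R. Kumar, P. Manurangsi. Computational hardness of private coreset. arXiv:2602.17488.

[GGM86] O. Goldreich, S. Goldwasser, S. Micali. How to construct random functions. Journal of the ACM, 1986.

[GKRW18] R. Goyal, V. Koppula, A. Russell, B. Waters. Risky traitor tracing and new differential privacy negative results. CRYPTO 2018.

[GKW18] R. Goyal, V. Koppula, B. Waters. Collusion resistant traitor tracing from learning with errors. STOC 2018.

[GLL+26] E. Gribelyuk, H. Lin, X. Lyu, M. Majid, D. Woodruff, H. Yu, S. Zhou. Adaptive data analysis and adversarial robustness on insertion-deletion streams. arXiv:2611.08699.

[HILL99] J. Håstad, R. Impagliazzo, L. Levin, M. Luby. A pseudorandom generator from any one-way function. SIAM Journal on Computing, 1999.

[HR10] M. Hardt, G. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. FOCS 2010.

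[JLS21] A. Jain, H. Lin, A. Sahai. Indistinguishability obfuscation from well-founded assumptions. STOC 2021.

[KMOW17] P. Kothari, R. Mori, R. O'Donnell, D. Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.

[KMUW18] L. Kowalczyk, T. Malkin, J. Ullman, D. Wichs. Hardness of non-interactive differential privacy from one-way functions. CRYPTO 2018.

[KMUZ16] L. Kowalczyk, T. Malkin, J. Ullman, M. Zhandry. Strong hardness of privacy from weak traitor tracing. TCC 2016-B. arXiv:1607.06141.

[LT24] X. Lyu, K. Talwar. Fingerprinting codes meet geometry: Improved lower bounds for private query release and adaptive data analysis. arXiv:2412.14396.

[NRS07] K. Nissim, S. Raskhodnikova, A. Smith. Smooth sensitivity and sampling in private data analysis. STOC 2007.

[SS10] A. Sahai, H. Seyalioglu. Worry-free encryption: Functional encryption with public keys. CCS 2010.

[SU16] T. Steinke, J. Ullman. Between pure and approximate differential privacy. Journal of Privacy and Confidentiality, 2016.

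[SW14] A. Sahai, B. Waters. How to use indistinguishability obfuscation: Deniable encryption, and more. STOC 2014.

[Tar03] G. Tardos. Optimal probabilistic fingerprint codes. STOC 2003.

[Ull13] J. Ullman. Answering $n^{2+o(1)}$ counting queries with differential privacy is hard. STOC 2013.

[UV11] J. Ullman, S. Vadhan. PCPs and the hardness of generating private synthetic data. TCC 2011.
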